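# The additive basis conjecture and the Alon–Jaeger–Tarsi conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every odd prime $p$, the multiset union of any $(3p-1)/2$ bases of $\mathbb F_p^n$ is an additive basis. This settles the additive basis conjecture of Jaeger, Linial, Payan and Tarsi, and the result extends to all finite abelian $p$-groups. We also prove the Alon–Jaeger–Tarsi conjecture in all remaining cases, in a list version. The calculus of finite differences reduces both problems to one non-vanishing theorem for products of linear forms, which we prove using logarithmic de Rham complexes in characteristic $p$.

## 1. Introduction

### The additive basis conjecture

A multiset in an abelian group $G$ is an *additive basis* if every element of $G$ is the sum of a submultiset. Jaeger, Linial, Payan and Tarsi [JLPT] conjectured that for each prime $p$ there is a constant $c(p)$, independent of $n$, such that the multiset union of any $c(p)$ bases of $\mathbb F_p^n$ is an additive basis. The case $p=2$ is trivial. The best previous results are as follows.

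- Alon, Linial and Meshulam [ALM] showed that $O(p\log n)$ bases suffice.
- Lev, Muzychuk and Pinchasi [LMP] showed that more than $2q\ln\log_2|G|$ generating sets suffice in an abelian group $G$ of exponent $q$.
- Esperet, de Joannis de Verclos, Le and Thomassé [EVLT] proved the conjecture for vectors with at most two nonzero entries.
- Nagy, Pach and Tomon [NPT] proved a weak form, with a suitable set of $O(\log p)$ coefficients in place of $\{0,1\}$.
- Yu [Yu] proved the case $p=3$, with four bases.

To our knowledge, the conjecture was open for every $p\ge5$.

**Theorem A.** *Let $G$ be a finite abelian $p$-group of exponent $q>1$. The multiset union of any $\lceil 3q/2\rceil-1$ generating sets of $G$ is an additive basis. In particular, the additive basis conjecture holds, with $c(p)=(3p-1)/2$ for odd $p$.*

The group $\mathbb Z/q$ needs $q-1$ copies of $\{1\}$, so the bound has the right order of magnitude. We do not reach the value $c(p)=p$ conjectured in [ALM].

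### The Alon–Jaeger–Tarsi conjecture

This conjecture states that for every invertible matrix $M$ over a field with at least four elements, there is a vector $x$ such that neither $x$ nor $Mx$ has a zero entry. It is trivial for infinite fields. Alon and Tarsi [AT] proved it for finite fields of non-prime order. Nagy and Pach [NP] proved it for primes $p>61$ with $p\ne79$, leaving seventeen primes. They also allowed $k\ge2$ forbidden values per entry when $p>k^{Ck}$, for an absolute constant $C$.

**Theorem B.** *Let $p$ be an odd prime and $M\in\mathrm{GL}_n(\mathbb F_p)$. Let $A_1,\dots,A_n,B_1,\dots,B_n\subseteq\mathbb F_p$ each have at least $(p+3)/2$ elements. Then some $x\in\prod A_i$ satisfies $Mx\in\prod B_i$.*

For $p\ge5$ we may take every list to be $\mathbb F_p^\times$. Together with [AT], **this proves the Alon–Jaeger–Tarsi conjecture in full.** The list size is optimal when $p\equiv3\pmod4$ (Section 6).

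### The main theorem

Let $\ell_1,\dots,\ell_N$ be linear forms on a vector space, with repetitions allowed. For $S\subseteq\{1,\dots,N\}$ and a subspace $V$, put
$$\ell_S=\prod_{i\in S}\ell_i,\qquad m(V)=\#\{i:\ell_i|_V\neq0\}.$$
Write $\langle x\rangle$ for the least multiple of $p$ that is strictly greater than $x$.

**Theorem C.** *Let $K$ be a field of characteristic $p$, let $q>1$ be a power of $p$, and let $\ell_1,\dots,\ell_N\in K[z_1,\dots,z_n]$ be linear forms. Suppose that every chain of subspaces $0=V_0\subsetneq V_1\subsetneq\dots\subsetneq V_s\subseteq K^n$ with $s\ge1$ satisfies*
$$2\sum_{j=1}^s\big\langle m(V_j)-m(V_{j-1})\big\rangle>q\,(2\dim V_s+s-1).\tag{1}$$
*Then $(z_1\cdots z_n)^{q-1}$ has a nonzero coefficient in $\ell_S$ for some $S$.*

### Method and credits

We start from the calculus used by Clark and Schauz [CS], following Wilson and Aichinger–Moosbauer. Difference operators are treated as elements of a group ring, translations are expanded in binomial coefficients, and all terms above the maximal functional degree vanish. This reduces Theorems A and B to Theorem C. Related reductions, through permanents and group rings, appear in [AT], [ALM] and [NP].

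Clark and Schauz discard error terms by trading degree against $p$-adic valuation. Our proof of Theorem C makes an analogous trade between degree and cohomological degree (Proposition 6). This estimate is the main new step.

The span of the $\ell_S$ is a zonotopal space [AP, HR]. Crowley and Larson [CL] realize such spaces, and their analogues for differential forms, as sections on augmented wonderful varieties, and prove vanishing theorems. Lemma 2 is of this kind; we prove what we need in every characteristic. Comparing logarithmic de Rham complexes with different pole orders in characteristic $p$ is a technique used by Hara [H].

## 2. Theorem C implies Theorems A and B

For $v\in(\mathbb Z/q)^n$, let $\ell_v=\sum_jv_jz_j\in\mathbb F_p[z_1,\dots,z_n]$.

**Lemma 1.** *Let $v_1,\dots,v_t\in G=(\mathbb Z/q)^n$. Suppose that the coefficient $\kappa$ of $(z_1\cdots z_n)^{q-1}$ in $\prod_i\ell_{v_i}^{a_i}$ is nonzero. If $L_i\subseteq\{0,\dots,p-1\}$ and $|L_i|>a_i$, then every element of $G$ has the form $\sum_ix_iv_i$ with $x_i\in L_i$.*

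*Proof.* Put $\Delta_v=[v]-[0]\in\mathbb F_p[G]$. Sending $z_j$ to the difference operator of the $j$-th standard generator identifies $\mathbb F_p[G]$ with $\mathbb F_p[z]/(z_1^q,\dots,z_n^q)$. In this ring $\Delta_v$ equals $\ell_v$ plus terms of higher degree, all monomials of degree greater than $(q-1)n$ vanish, and
$$(z_1\cdots z_n)^{q-1}=\sum_{g\in G}[g].$$

Since $a_i<|L_i|\le p$, the functions $\binom xk$ with $0\le k\le a_i$ are linearly independent on $L_i$ over $\mathbb F_p$. Choose $c_i:L_i\to\mathbb F_p$ such that $\sum_xc_i(x)\binom xk$ is $0$ for $k<a_i$ and $1$ for $k=a_i$. The binomial expansion $[xv]=\sum_k\binom xk\Delta_v^k$ gives
$$\theta_i:=\sum_{x\in L_i}c_i(x)[xv_i]=\ell_{v_i}^{a_i}+(\text{terms of degree}>a_i).$$
As $\sum a_i=(q-1)n$, we obtain $\prod_i\theta_i=\kappa\sum_g[g]$. Every element in the support of the left side has the required form. ∎

*Proof of Theorem A.* Choose a surjection $(\mathbb Z/q)^n\to G$ that is an isomorphism modulo $p$, and lift the $c=\lceil3q/2\rceil-1$ generating sets. The forms attached to each lifted set span the dual of $\mathbb F_p^n$, so $m(V)\ge c\dim V$ for all $V$.

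For a chain with $\dim V_s=k$ we have $k\ge s$, and the left side of (1) is at least
$$2m(V_s)+2s\ \ge\ (3q-2)k+2s\ \ge\ 2qk+qs.$$
So (1) holds. Apply Theorem C, and then Lemma 1 with $L_i=\{0,1\}$. ∎

*Proof of Theorem B.* Let $v_1,\dots,v_{2n}$ be the columns of $M$ and of $-I$. Take $q=p$, and repeat each form $\ell_{v_i}$ exactly $(p+1)/2$ times.

Given a chain, let $t_j$ count the indices $i\le2n$ for which $\ell_{v_i}$ vanishes on $V_{j-1}$ but not on $V_j$. The $v_i$ form two bases, so $\sum t_j\ge2\dim V_s$. The number $2\langle t_j(p+1)/2\rangle$ is a multiple of $p$ greater than $pt_j$, so it is at least $p(t_j+1)$. Hence the left side of (1) is at least $p(2\dim V_s+s)$.

Theorem C therefore supplies exponents $a_i\le(p+1)/2$ as in Lemma 1. Use that lemma to represent $0$ with the lists $A_1,\dots,A_n,B_1,\dots,B_n$. ∎

## 3. Logarithmic forms

From now on $K$ is algebraically closed. This loses nothing, because we use (1) only for subspaces that are $0$ or intersections of kernels of the $\ell_i$.

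An *arrangement* $\mathcal A$ consists of a vector space $U$ of dimension $n$, linear forms $\ell_1,\dots,\ell_N$ on $U$, and a finite family $\mathcal L$ of subspaces. We require $\mathcal L$ to be closed under intersection and to contain $0$, $U$ and every $\ker\ell_i$. Zero forms and $N=0$ are allowed.

Each $V\in\mathcal L$ gives two further arrangements.

- On $V$, take the restricted forms and the members of $\mathcal L$ inside $V$. The counting function is the restriction of $m$.
- On $U/V$, take the forms vanishing on $V$ and the images of the members containing $V$. We call this arrangement $\mathcal A^V$. Its counting function is $m^V(V'/V)=m(V')-m(V)$.

### 3.1. The compactification

Let $X=X_U$ be the closure of $U$ in $\prod_{V\in\mathcal L}\mathbb P(U/V\oplus K)$. Translations and scalings of $U$ extend to $X$. This is the wonderful model of the subspaces $\mathbb P(V)\subset\mathbb P(U\oplus K)$, for the maximal building set. We use the following standard facts about it [DP, Li].

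**(W1)** The variety $X$ is smooth and projective. It is obtained from $\mathbb P(U\oplus K)$ by blowing up the strict transforms of the $\mathbb P(V)$, for $0\ne V\ne U$, in order of increasing dimension. Each centre is smooth, lies in the strict transform of $\mathbb P(U)$, and is transversal to the intersections of the earlier exceptional divisors.

**(W2)** The boundary $D=X\setminus U$ is a simple normal crossings divisor, with one component $D_V$ for each nonzero $V\in\mathcal L$. Components meet exactly when their indices form a chain. There is a natural isomorphism $D_V\cong Y_V\times X_{U/V}$, where $Y_V$ is the component indexed by $V$ in $X_V$.

**(W3)** Suppose that $\xi\in X$ lies on exactly $D_{V_1},\dots,D_{V_s}$, where $0=V_0\subsetneq\dots\subsetneq V_s$. Then $\xi$ determines points $\xi_j\in\mathbb P(V_j/V_{j-1})$. For each $j$, choose linear forms $x_j,y_{j1},y_{j2},\dots$ on $U$ that vanish on $V_{j-1}$ and induce a basis of $(V_j/V_{j-1})^*$, with $x_j(\xi_j)\ne0$. Choose a basis $w_1,w_2,\dots$ of $(U/V_s)^*$, and put $x_{s+1}=1$. Then
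$$t_j=x_{j+1}/x_j,\qquad y_{jk}/x_j,\qquad w_k$$
are coordinates on a Zariski neighbourhood of $\xi$, in which $D_{V_j}=\{t_j=0\}$.

In particular, the pole order of a polynomial $f$ along $D_V$ is $\deg_Vf$, its degree on a general translate of $V$.

Each $\ell_i$ extends to a morphism $X\to\mathbb P^1$, since $\ker\ell_i\in\mathcal L$. Comparing poles gives
$$\mathcal O_X\Big(\sum_Vm(V)D_V\Big)\cong\bigotimes_i\ell_i^*\mathcal O_{\mathbb P^1}(1).\tag{2}$$

For a function $g:\mathcal L\setminus\{0\}\to\mathbb Z$, define
$$\mathcal K(g)=\mathcal K_U(g)=\Omega_X^\bullet(\log D)\Big(\sum_Vg(V)D_V\Big).$$
This is a complex of sheaves of rational forms under the exterior derivative $d$. An integer in place of $g$ denotes a constant function, and $\delta_V$ denotes the indicator function of the element $V\in\mathcal L$. Write $dz=dz_1\wedge\dots\wedge dz_n$.

**Lemma 2.**

(a) *$H^a(X,\mathcal K^b(r))=0$ for $a>0$ and all integers $r\ge0$. Also $H^0(X,\mathcal K^b(0))=0$ for $b>0$.*

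(b) *$H^a(X,\mathcal K^b(m))=0$ for $a>0$.*

(c) *If $f\,dz\in H^0(X,\mathcal K^n(m))$, then $f$ is a linear combination of the $\ell_S$.*

*Proof.* (a) Consider one blow-up $\pi$ in (W1), with exceptional divisor $E$. Locally the boundary is $ts_1\cdots s_l=0$ and the centre is $t=x_1=\dots=x_k=0$, where these functions are part of a coordinate system. The logarithmic $1$-forms have a basis consisting of $d\log t$, the $d\log s_i$, the differentials of the remaining coordinates, and
$$\eta_i=dx_i-x_i\,d\log t=t\,d(x_i/t)\qquad(1\le i\le k).$$

On the blow-up, the logarithmic $1$-forms are obtained by allowing a simple pole along $E$ in the coefficient of each $\eta_i$. This is clear in the chart where $E=\{t=0\}$. In the chart $t=x_1t'$, $x_i=x_1x_i'$, it follows from
$$\eta_1=-x_1\,d\log t',\qquad \eta_i=x_1(dx_i'-x_i'\,d\log t')\quad(i>1).$$
Thus, locally over the base, the logarithmic $b$-forms are a direct sum of sheaves $\mathcal O(jE)$ with $0\le j\le k$. The centre has codimension $k+1$, so $R\pi_*\mathcal O(jE)=\mathcal O$ for these $j$. Hence $R\pi_*$ takes logarithmic $b$-forms to logarithmic $b$-forms.

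The divisor $D$ is the pullback of the hyperplane at infinity $H_\infty$, and $\Omega^1_{\mathbb P^n}(\log H_\infty)\cong\mathcal O(-1)^n$. The projection formula gives
$$H^a(X,\mathcal K^b(r))\cong H^a(\mathbb P^n,\mathcal O(r-b))^{\oplus\binom nb}.$$
Since $r-b\ge-n$, this proves (a).

(b) Induct on $N$, over all arrangements. The case $N=0$ is (a), and zero forms can be deleted. So let $\ell_N\ne0$, put $U'=\ker\ell_N$, and let $m'$ count the first $N-1$ forms.

Let $H\subset X$ be the fibre of $\ell_N$ over $0$. Translation along a vector outside $U'$ identifies $\ell_N^{-1}(\mathbb A^1)$ with $\mathbb A^1\times H$, compatibly with the boundary. So $H$ is smooth and irreducible, and is the closure of $U'$. By the definition of $X$, this closure is $X_{U'}$. The product structure and (2) give an exact sequence of sheaves
$$0\to\mathcal K_U^b(m')\xrightarrow{\ \ell_N\ }\mathcal K_U^b(m)\to\mathcal K_{U'}^b(m')\oplus\mathcal K_{U'}^{b-1}(m')\to0.$$
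The outer terms have no higher cohomology by induction.

(c) By (W3), $dz$ has a pole of order $\dim V$ along $D_V$ as a section of $\Omega^n_X(\log D)$. Hence $f$ is a polynomial with $\deg_Vf\le m(V)$ for all $V\in\mathcal L$. We show by induction on $N$ that every such polynomial lies in the span of the $\ell_S$.

If $N=0$, then $f$ is constant. Otherwise we may assume $\ell_N\neq0$ and use the notation of (b). By induction on $U'$, some combination $f_0$ of the $\ell_S$ with $N\notin S$ agrees with $f$ on $U'$. Write $f-f_0=\ell_Nf_1$. Then $\deg_Vf_1\le m(V)-\deg_V\ell_N=m'(V)$, so the induction hypothesis applies to $f_1$. ∎

### 3.2. The filtration by pole order

For $u\in U$, let $\iota_u$ be contraction with the constant vector field $u$. Define divided derivatives of rational forms by the Taylor expansion
$$\omega(z+tu)=\sum_{a\ge0}t^a\,\partial_u^{(a)}\omega,$$
where $t$ is a constant parameter. Translations act on $X$ and preserve every $D_V$. Hence $\iota_u$ and $\partial_u^{(a)}$ act on the sections of $\mathcal K(g)$ over every open set.

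The *degree* of a homogeneous form is its degree under scaling, so $z_i$ and $dz_i$ both have degree $1$.

For nonzero $V\in\mathcal L$, put
$$\mathcal B_V(g)=\mathcal K_V(g)/\mathcal K_V(g-\delta_V),\qquad g^V(V'/V)=g(V')-g(V).$$
Thus $\mathcal B_V(g)$ is a complex of sheaves on $Y_V$.

**Lemma 3.** *A choice of complement $U=V\oplus W$ gives an isomorphism of complexes on $D_V$,*
$$\mathcal K_U(g)/\mathcal K_U(g-\delta_V)\ \cong\ \mathcal B_V(g)\boxtimes\mathcal K_{U/V}(g^V).$$
*It respects scaling. For $u\in W$, the operators $\iota_u$ and $\partial_u^{(a)}$ act on the second factor only, with the usual sign rule. All sections of $\mathcal B_V(g)$ have degree $g(V)$, and $\mathcal B_V(g)$ is contractible if $p\nmid g(V)$.*

*Proof.* Put $e=g(V)$. In a rational form $\omega$, substitute $(v,w)\mapsto(\lambda v,w)$, with $\lambda$ a constant parameter. Expand the result as a Laurent series in $\lambda^{-1}$, and let $\operatorname{in}(\omega)$ be the coefficient of $\lambda^e$. The map $\operatorname{in}$ commutes with $d$, with scaling, and with $\iota_u$ and $\partial_u^{(a)}$ for $u\in W$.

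At a point of $D_V$, use (W3) with $V=V_i$. Choose the forms $x_j,y_{jk}$ with $j\le i$ to vanish on $W$. A local basis $(\omega_\alpha)$ of $\mathcal K_U(g)$ consists of the wedge products of the forms $d\log x_j$, $d(y_{jk}/x_j)$ and $dw_k$, each multiplied by
$$\prod_jt_j^{-g(V_j)}=\prod_jx_j^{\,g(V_j)-g(V_{j-1})},\qquad\text{where } g(0)=0.$$
The substitution multiplies each $\omega_\alpha$ by $\lambda^e$, multiplies $t_i$ by $\lambda^{-1}$, and fixes the other coordinates. Therefore
$$\operatorname{in}\Big(\sum f_\alpha\omega_\alpha\Big)=\sum(f_\alpha|_{t_i=0})\,\omega_\alpha .$$
The kernel is $\mathcal K_U(g-\delta_V)$. The same computation on $X_V$ identifies $\mathcal B_V(g)$ with a sheaf of rational forms on $V$ of degree $e$.

The coordinates other than $t_i$ split into coordinates on $Y_V$ and coordinates on $X_{U/V}$. Separating the factors with $j\le i$ from the others expresses the $\omega_\alpha$ as the products of the basis elements of $\mathcal B_V(g)$ and of $\mathcal K_{U/V}(g^V)$. So the image of $\operatorname{in}$ is the stated external product.

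Finally, the Euler vector field $\theta$ of $V$ is regular on $X_V$ and tangent to the boundary, so $\iota_\theta$ acts on $\mathcal B_V(g)$. Cartan's formula gives $d\iota_\theta+\iota_\theta d=e$ there. This proves the last claim. ∎

For $r\ge1$, put $\mathcal B_{V,r}=\mathcal B_V(m+r-1+\delta_V)$. Its sections have degree $m(V)+r$.

**Lemma 4.**

(a) *The complex $\mathcal K(m+r)/\mathcal K(m+r-1)$ has a finite filtration with one successive quotient for each nonzero $V\in\mathcal L$. This quotient is of the type in Lemma 3 and is isomorphic to*
$$\mathcal B_{V,r}\boxtimes\mathcal K_{U/V}(m^V).$$
*The first subcomplex in the filtration is $\mathcal B_{U,r}$.*

(b) *$H^a(Y_V,\mathcal B_{V,r}^b)=0$ if $a+b>\dim V$.*

*Proof.* (a) Pass from $m+r-1$ to $m+r$ by raising one value at a time, in order of decreasing $\dim V$. Just after the value at $V$ is raised, the function equals $m+r$ on the subspaces containing $V$, and $m+r-1$ on the nonzero proper subspaces of $V$. Apply Lemma 3.

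(b) Induct on $\dim V$, over all arrangements. We may take $V=U$. Each morphism $\ell_i$ is constant on $D_U=Y_U$, so the line bundle (2) is trivial there. Hence the sheaf $\mathcal B_{U,r}^b$ does not change, up to isomorphism, if we delete all the forms and keep $\mathcal L$. So assume $m=0$.

Let $\mathcal R=\mathcal K(r)/\mathcal K(r-1)$. By Lemma 2(a), $H^a(\mathcal R^b)=0$ for $a>0$. Also $\mathcal R^b=0$ for $b>n$.

The quotient $\mathcal R'=\mathcal R/\mathcal B_{U,r}$ is filtered by the complexes $\mathcal B_{V,r}\boxtimes\mathcal K_{U/V}(0)$ with $V\ne U$. Lemma 2(a), the Künneth formula and induction give $H^a(\mathcal R'^{\,b})=0$ for $a+b>n-1$. So when $a+b>n$, both ends of the exact sequence
$$H^{a-1}(\mathcal R'^{\,b})\to H^a(\mathcal B_{U,r}^b)\to H^a(\mathcal R^b)$$
vanish. ∎

## 4. A functor that isolates the coefficient

We work with bigraded complexes $C=\bigoplus C^{c,e}$ of vector spaces. Here $c$ is the cohomological degree, $e$ is the scaling degree, and the differential has bidegree $(1,0)$. Signs are governed by $c$.

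The *weight* of the bidegree $(c,e)$ is $2e-qc$. Put
$$\operatorname{wt}C=\inf\{2e-qc:\ H^{c,e}(C)\ne0\},$$
with $\inf\emptyset=+\infty$. Lower bounds on $\operatorname{wt}$ are preserved by extensions and direct limits, and they add under tensor products.

Fix a basis $u_1,\dots,u_n$ of $U$, with dual coordinates $z_1,\dots,z_n$. Consider the operators
$$h_i=\iota_{u_i}\partial_{u_i}^{(p-1)},\qquad \sigma_{i,\rho}=\partial_{u_i}^{(\rho)}\quad(\rho\text{ a power of }p,\ 1<\rho<q).$$
Their bidegrees are $(-1,-p)$ and $(0,-\rho)$. When $q=p$, only the $h_i$ occur.

We have $\partial_u^{(a)}\partial_u^{(b)}=\binom{a+b}a\partial_u^{(a+b)}$. Together with Cartan's formula, this gives
$$dh_i+h_id=\partial_{u_i}^{(1)}\partial_{u_i}^{(p-1)}=0,\qquad h_i^2=0,\qquad\sigma_{i,\rho}^p=0.$$
The $h_i$ anticommute. The $\sigma_{i,\rho}$ commute with $d$, with the $h_j$, and with each other. Thus each $\mathcal K(g)$ is a sheaf of differential graded modules over the algebra
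$$\Lambda=\bigotimes_i\Big(K[h_i]/(h_i^2)\otimes\bigotimes_\rho K[\sigma_{i,\rho}]/(\sigma_{i,\rho}^p)\Big),$$
which has zero differential.

Over each one-generator factor, resolve $K$ by the free module on $\gamma_0,\gamma_1,\dots$ with the following differential.

- For $K[h]/(h^2)$, put $d\gamma_j=h\gamma_{j-1}$. Then $\gamma_j$ has bidegree $(-2j,-pj)$ and weight $2j(q-p)$.
- For $K[\sigma]/(\sigma^p)$ with $\sigma=\sigma_{i,\rho}$, put $d\gamma_{2j+1}=\sigma\gamma_{2j}$ and $d\gamma_{2j}=\sigma^{p-1}\gamma_{2j-1}$. Then $\gamma_{2j}$ has bidegree $(-2j,-p\rho j)$ and weight $2j(q-p\rho)$. Passing to $\gamma_{2j+1}$ adds $(-1,-\rho)$ to the bidegree and $q-2\rho$ to the weight.

Let $P\to K$ be the tensor product of these resolutions. Since $p\rho\le q$, **every element of the resulting $\Lambda$-basis of $P$ has nonnegative weight.**

For a differential graded $\Lambda$-module $C$, define
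$$TC=P\otimes_\Lambda C.$$
For $I\subseteq\{1,\dots,n\}$, define $T_IC$ in the same way, using only the factors with $i\in I$. These functors have three properties.

**(T1)** They are exact, commute with direct limits, and preserve quasi-isomorphisms. For the last claim, filter $P$ by the cohomological degrees of its basis elements. This gives an exhaustive increasing filtration of $TC$, starting at $0$, whose quotients are sums of shifts of $C$. So $TC$ is acyclic whenever $C$ is.

**(T2)** $\operatorname{wt}TC\ge\operatorname{wt}T_IC$. Indeed, filter only the factors of $P$ with $i\notin I$. The quotients are then sums of copies of $T_IC$, shifted by bidegrees of nonnegative weight.

**(T3)** If $C^c=0$ for $c>n$, then
$$H^n(TC)=C^n\Big/\Big(dC^{n-1}+\sum_{i,\rho}\sigma_{i,\rho}C^n\Big).$$
This is read off from the basis elements of $P$ in cohomological degrees $0$ and $-1$.

Let $\Omega_U$ be the de Rham complex of polynomial forms on $U$.

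**Lemma 5.** $\operatorname{wt}T\Omega_U=qn$.

*Proof.* The complex $T\Omega_U$ is a tensor product over the coordinates, so assume $n=1$. Let $F$ be the span of the forms $z^{pj}$ and $z^{pj+p-1}dz$ for $j\ge0$. It has zero differential, and its inclusion in $\Omega_U$ is a quasi-isomorphism.

The nonzero monomials in the $\sigma_\rho$ are, up to nonzero scalars, the operators $\partial^{(a)}$ with $0\le a<q$ and $p\mid a$. By Lucas's theorem, $\binom{q\nu+q-1}a\ne0$ in $K$ for these $a$, and $h(z^{pj+p-1}dz)=z^{pj}$. Hence $F$ is a free $\Lambda$-module on the forms $z^{q\nu+q-1}dz$ with $\nu\ge0$.

These forms therefore give a basis of $H(T\Omega_U)$. Their bidegrees are $(1,q\nu+q)$, so their weights are $q+2q\nu$. ∎

## 5. The weight estimate

For an arrangement $\mathcal A$, define the differential graded $\Lambda$-modules
$$Z(\mathcal A)=\Gamma(X,\mathcal K(m))\subseteq\Omega_U,\qquad Q(\mathcal A)=\Omega_U/Z(\mathcal A).$$
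Put
$$\varphi(\mathcal A)=\min\Big[\sum_{j=1}^s\big(2\langle m(V_j)-m(V_{j-1})\rangle-q\big)-2q\dim V_s\Big].$$
The minimum is over chains $0=V_0\subsetneq\dots\subsetneq V_s$ in $\mathcal L$ with $s\ge1$, and it is $+\infty$ if $U=0$.

A chain with $V_1=V$ either stops at $V$ or continues as a chain of $\mathcal A^V$. Hence, for nonzero $V\in\mathcal L$,
$$\varphi(\mathcal A)\le2\langle m(V)\rangle-q-2q\dim V+\min\{0,\varphi(\mathcal A^V)\}.\tag{3}$$

**Proposition 6.** *For every arrangement and every choice of basis of $U$,*
$$\operatorname{wt}TQ(\mathcal A)\ge qn+q+\varphi(\mathcal A),\tag{4}$$
$$\operatorname{wt}TZ(\mathcal A)\ge qn+\min\{0,\varphi(\mathcal A)\}.\tag{5}$$

*Proof.* Induct on $n$. For $n=0$ we have $Z=K$ and $Q=0$. Let $n>0$.

*Step 1: passing to sheaves.* For the complexes of sheaves below, let $R\Gamma$ be the total Čech complex of a finite cover by scaling-invariant affine open sets. Products of standard charts in $\prod\mathbb P(U/V\oplus K)$ give such a cover. The Čech complexes are bigraded $\Lambda$-modules, and $R\Gamma$ is exact on our complexes because their terms are quasi-coherent. The comparison maps between different covers, including products of covers, are natural in the sheaf. So they commute with $\Lambda$, and so does the Künneth quasi-isomorphism.

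The union $\mathcal K(\infty)=\bigcup_r\mathcal K(m+r)$ is the direct image of the de Rham complex of the affine variety $U$. Its terms have no higher cohomology, and its global sections are $\Omega_U$. By Lemma 2(b), the natural maps
$$Z(\mathcal A)\to R\Gamma\mathcal K(m),\qquad Q(\mathcal A)\to R\Gamma\big(\mathcal K(\infty)/\mathcal K(m)\big)$$
are quasi-isomorphisms of $\Lambda$-modules.

Let $C_{V,r}$ be $R\Gamma$ of the quotient indexed by $V$ in Lemma 4(a). The filtration in that lemma is stable under $\Lambda$. By (T1), it suffices for (4) to prove the same lower bound for every $TC_{V,r}$.

*Step 2: the first factor.* Put $k=\dim V$. By Lemma 3, the cohomology of $R\Gamma\mathcal B_{V,r}$ lies in scaling degree $e=m(V)+r$, and it vanishes unless $p\mid e$. Since $r\ge1$, nonzero cohomology forces $e\ge\langle m(V)\rangle$. By Lemma 4(b) and the hypercohomology spectral sequence, the cohomology lies in degrees $c\le k$. Thus
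$$\operatorname{wt}R\Gamma\mathcal B_{V,r}\ge2\langle m(V)\rangle-qk.\tag{6}$$

*Step 3: the second factor.* Choose $I$ such that the $u_i$ with $i\in I$ span a complement $W$ of $V$. Their images form a basis of $U/V$. Apply Lemma 3 with this $W$, then the Künneth formula, then Lemma 2(b) for $\mathcal A^V$. The operators indexed by $I$ act on the second factor only, so
$$T_IC_{V,r}\simeq R\Gamma\mathcal B_{V,r}\otimes TZ(\mathcal A^V),$$
where $T$ on the right refers to the induced basis of $U/V$. Using (T2), (6), the induction hypothesis and (3), we obtain
$$\begin{aligned}
\operatorname{wt}TC_{V,r}&\ge2\langle m(V)\rangle-qk+q(n-k)+\min\{0,\varphi(\mathcal A^V)\}\\
&\ge qn+q+\varphi(\mathcal A).
\end{aligned}$$
This proves (4).

*Step 4: the bound for $Z$.* Consider the exact sequence
$$H^{c-1,e}(TQ)\to H^{c,e}(TZ)\to H^{c,e}(T\Omega_U).$$
If the right term is nonzero, then $2e-qc\ge qn$ by Lemma 5. If the left term is nonzero, then (4) gives $2e-q(c-1)\ge qn+q+\varphi(\mathcal A)$, that is, $2e-qc\ge qn+\varphi(\mathcal A)$. This proves (5). ∎

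*Proof of Theorem C.* Take $U=K^n$ with its standard basis. Let $\mathcal L$ consist of $0$, $U$ and all intersections of kernels of the $\ell_i$. Hypothesis (1) gives $\varphi(\mathcal A)>-q$, so $\operatorname{wt}TQ>qn$ by (4).

The form $\omega_0=(z_1\cdots z_n)^{q-1}dz$ has bidegree $(n,qn)$, which has weight $qn$. Its class in $H^n(TQ)$ is therefore zero. By (T3), there are polynomials $f$ and $f_{i,\rho}$, with $f\,dz\in Z(\mathcal A)$, such that
$$(z_1\cdots z_n)^{q-1}=f+\sum_{i=1}^n\ \sum_{\rho\in\{1,p,\dots,q/p\}}\partial_{u_i}^{(\rho)}f_{i,\rho}.$$
The terms with $\rho=1$ come from the exact forms.

By Lucas's theorem, $\binom{q-1+\rho}{\rho}\equiv0\pmod p$ for each of these $\rho$. So the monomial $(z_1\cdots z_n)^{q-1}$ does not occur in the double sum, and it has coefficient $1$ in $f$. By Lemma 2(c), $f$ is a linear combination of the $\ell_S$. The monomial therefore occurs in some $\ell_S$. ∎

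## 6. Sharpness and two consequences

**Sharpness of Theorem B.** Let $p=2h+1$ with $h$ odd, and let $M(x,y)=(x+y,x-y)$. Take
$$A_1=A_2=\{0,\dots,h\},\qquad B_2=\{\pm\tfrac{h+1}2,\dots,\pm h\},\qquad B_1=h+B_2.$$
All four lists have $(p+1)/2$ elements. For $0\le x,y\le h$ we have $|x+y-h|+|x-y|\le h$, whereas $M(x,y)\in B_1\times B_2$ would force this sum to be at least $h+1$. So the list size $(p+3)/2$ cannot be lowered when $p\equiv3\pmod4$.

**Permanents.** Let $K$ have odd characteristic $p$. Place $(3p-1)/2$ invertible $n\times n$ matrices side by side, and repeat each row $p-1$ times. Then some $(p-1)n\times(p-1)n$ submatrix has nonzero permanent.

Indeed, view the original columns as linear forms. The permanent on a column set $S$ is $((p-1)!)^n$ times the coefficient in Theorem C with $q=p$, and (1) holds as in the proof of Theorem A. This extends Yu's theorem [Yu] from characteristic $3$ to every odd characteristic.

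**List flows.** Let $p$ be an odd prime. Suppose that each arc of a digraph has a list of two distinct elements of $\mathbb F_p$, and that the underlying graph is $(3p-1)$-edge-connected. Then every function on the vertices with sum zero is the boundary of a flow with values in the lists.

Indeed, the Nash-Williams–Tutte theorem gives $(3p-1)/2$ edge-disjoint spanning trees. Multiply the signed incidence vector of each arc by the difference of its two list values. Each tree then gives a basis of the space of functions with sum zero. Start with the first value on every arc; Theorem A supplies a set of arcs to switch. The connectivity required in [EVLT] was $(6p-8)(p-1)$.
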